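\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\sumflat}{\sideset{}{^\flat}\sum}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\G}{\mathbf G}
\newcommand{\cc}{\mathfrak c}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Av}{\mathsf E}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[A positive proportion of simultaneous non-vanishing]{A positive proportion of simultaneous non-vanishing for twists of $\GL_3$, $\GL_2$ and $\GL_1$ $L$-functions}
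\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $F$ be a Hecke--Maass cusp form for $\SL_3(\Z)$ and $f$ a Hecke cusp form for $\SL_2(\Z)$. We prove unconditionally that $L(1/2,F\times\chi)$, $L(1/2,f\times\chi)$ and $L(1/2,\chi)$ are all non-zero for a \emph{positive proportion} of primitive Dirichlet characters $\chi$. The main input is an asymptotic formula, with a power saving and over all moduli of size $Q$, for the first moment of $L(1/2,F\times\chi)$ against an \emph{arbitrary} Dirichlet polynomial of length $Q^{2-\sigma}$.
\end{abstract}
\maketitle

\section{Introduction}

For a fixed cusp form $\pi$ on $\GL_m$, one expects $L(1/2,\pi\times\chi)\neq0$ for almost all primitive characters $\chi$. Any finite collection of forms should therefore have many non-vanishing twists in common. Positive proportions are known for some collections of small degree, for instance for three Dirichlet $L$-functions by Zacharias \cite{Z}. The problem is much harder once a form of degree $m\ge3$ is involved.

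Luo \cite{Luo} found infinitely many non-vanishing twists for $m=3$ by evaluating a first moment over factorable moduli, and Blomer--Li \cite{BL} extended that evaluation to all moduli. Radziwi\l\l--Yang \cite{RY} treated $m=4$. Li--Li--Lin \cite{LLL} showed that $L(1/2,F\times\chi)L(1/2,\chi)\ne0$ infinitely often for $F$ on $\GL_3$; see also Ghosh--Mitra \cite{GM}. Sharma \cite{Sh} then added a $\GL_2$ factor. The moduli used in \cite{LLL} and \cite{Sh} have density zero. The problem of obtaining a positive proportion is raised in \cite{LLL}, where it is tied to a power saving in the second moment of the product. That moment is comparable to the eighth moment of Dirichlet $L$-functions.

We obtain a positive proportion without evaluating this second moment, and we do so for the product of three $L$-values. Let $\mathcal F(Q)$ be the set of even primitive characters with conductor in $[Q,2Q]$, so that $|\mathcal F(Q)|\asymp Q^2$.

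\begin{theorem}\label{T1}
There is an absolute constant $c>0$ with the following property. Let $F$ be a Hecke--Maass cusp form for $\SL_3(\Z)$ and $f$ a holomorphic or Maass Hecke cusp form for $\SL_2(\Z)$. For all $Q\ge Q_0(F,f)$, at least $cQ^2$ characters $\chi\in\mathcal F(Q)$ satisfy
\[
L(1/2,F\times\chi)\,L(1/2,f\times\chi)\,L(1/2,\chi)\ne0.
\]
\end{theorem}

Further $\GL_3$ factors can be added, with a bounded number of exceptions at each step.

\begin{theorem}\label{T2}
There is an absolute constant $C$ with the following property. Let $G_1,\dots,G_J$ be distinct Hecke--Maass cusp forms for $\SL_3(\Z)$, and let $Q$ be large in terms of them. Let $\rho>0$ and let $\mathcal S\subset\mathcal F(Q)$ have at least $\rho Q^2$ elements. Then for all but at most $C/\rho$ indices $j$, there are at least $\rho^2Q^2/C$ characters $\chi\in\mathcal S$ with $L(1/2,G_j\times\chi)\ne0$.
\end{theorem}

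Both results rest on the following formula. Here $\sum^\flat$ runs over even primitive characters, $\phi^\flat(q)$ is their number, and $\lambda_F(m)$ are the Dirichlet coefficients of $L(s,F)$.

\begin{theorem}\label{T3}
Let $\Psi\in C_c^\infty(0,\infty)$, $0<\sigma\le1/4$ and $\delta=\sigma/3000$. For every positive integer $a\le Q^\delta$ and every complex sequence $\beta$ supported on $1\le n\le Q^{2-\sigma}$,
\begin{multline*}
\sum_q\Psi\Big(\frac qQ\Big)\sumflat_{\chi\bmod q}L(1/2,F\times\chi)\chi(a)\sum_n\beta_n\bar\chi(n)\\
=\sum_q\Psi\Big(\frac qQ\Big)\phi^\flat(q)\sum_{(am,q)=1}\frac{\lambda_F(m)\beta_{am}}{\sqrt m}+O(Q^{2-\delta}\|\beta\|).
\end{multline*}
\end{theorem}

The admissible length is essentially the whole range of the large sieve. Approximating $L(1/2,\bar\chi)$ by a smooth sum of length $Q^{3/2}$ gives the moment of \cite{LLL} over all moduli, with a power saving. More generally, Theorem \ref{T3} evaluates twisted mixed moments of degree six at the central point; see \eqref{mixed}. It needs neither the factorable moduli of \cite{Sh} nor the $t$-average of \cite{CKLT}. We have not optimized $c$ or $\delta$. We cannot exclude the exceptions in Theorem \ref{T2}, and the method gives no power saving for cusp forms on $\GL_4$.

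\vspace{2ex}
\textbf{Notation.} We write $\|\alpha\|$ for the $\ell^2$-norm, $S_\alpha(x)=\sum_m\alpha_me(mx)$, and $\cc_r(n)$ for the Ramanujan sum. A star restricts a sum to primitive characters or reduced residues. The letter $A$ denotes a constant and $\eps$ a small positive number; both may change between occurrences. Implied constants may depend on $\eps$, $\sigma$ and the forms. They depend on a smooth weight only through its support and, polynomially, through finitely many of its derivatives.

\section{Proof sketch}

Write $L_\pi=L(1/2,\pi\times\chi)$. To prove Theorem \ref{T1} we pair $L_F$ with $\overline{L_fL_1}$. At primes $p\le Q^\eta$ each side is multiplied by its own mollifier. At larger primes it is multiplied by a resonator for the other side. Theorem \ref{T3} shows that the resulting functions $\cX$ and $\cY$ have a correlation comparable to the product of their $L^2$-norms, uniformly for small $\eta$. A positive proportion would follow from H\"older's inequality if $\cY$ had a bounded moment of order greater than $2$. The mollified fourth moment of $L_f$ lies just outside the range of the large sieve. However, only the terms of $L_f$ with $n=Q^{1+O(\kappa)}$ cause this, where $Q^\kappa$ is the length of the mollifier. Their share of the $L^2$-norm is $O(\kappa^{1/2})$, so they can be discarded. Mollifiers modelled on short Euler products appear in Radziwi\l\l--Soundararajan \cite{RS}, and resonators in Soundararajan \cite{So}.

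For Theorem \ref{T3} we write $L_F$ as a sum slightly shorter than $Q^2$ plus a dual sum slightly longer than $Q$. The first is handled by a form of the asymptotic large sieve of Conrey--Iwaniec--Soundararajan \cite{CIS}, which we derive from the distribution of Farey fractions. The dual sum leads to
\[
\sum_{q\asymp Q}\ \sum_{m\le M}\ \sum_{n\le Q^2/H}\alpha_m\beta_n\operatorname{Kl}_3(mn;q),\qquad M\approx Q,
\]
where we need a power saving over the large sieve. Cauchy--Schwarz and Poisson summation in $n$ produce, roughly,
\[
\sum_{h\ll H}\sum_{m,m'}\alpha_m\overline{\alpha_{m'}}\sum_{q,q'}S(m,\bar hq';q)\,S(m',-\bar hq;q').
\]
Sharma \cite[\S2.4]{Sh} observed that such products are long-element Kloosterman sums for $\GL_3$. He proposed treating the case $M=1$, with $h$ very small, by an extension of work of Buttcane \cite{Bu}. Here the sums over $m,m'$ are as long as the modulus, so the dependence on $M$ and $h$ has to be sharp.

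We use positivity to complete the expression to the full long-element sum for $\Gamma_0(h)\subset\SL_3(\Z)$, the group studied in \cite{BBM}. This sum is an average of matrix coefficients of two Poincar\'e series near $\operatorname{diag}(X,1,X^{-1})$, where $X=hQ/M$. We bound the norms of the series by counting lattice points, in the spirit of Venkatesh \cite{V1}. Since the series are generic, the known bounds towards the archimedean Ramanujan conjecture save $X^{1/5}$.

Section \ref{S3} reduces the theorems to three propositions and a lemma, and Section \ref{S4} contains preliminary estimates. Proposition \ref{P1} is proved in Section \ref{S5}. Proposition \ref{P2} is proved in Section \ref{S6}, assuming the bound for long-element sums established in Section \ref{S7}. Section \ref{S8} carries out the mollification.

\section{Set up and key propositions}\label{S3}

Let $\pi$ be one of $1$, $f$, $f\boxplus1$ or a Hecke--Maass cusp form for $\SL_3(\Z)$, and let $d$ be its degree. Put $\epsilon_\chi=\tau(\chi)/\sqrt q$. For even primitive $\chi\bmod q$ with $q>1$ we have
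\begin{equation}\label{FE}
L(\tfrac12-w,\pi\times\chi)=\epsilon_\chi^d\,q^{dw}\gamma_\pi(w)L(\tfrac12+w,\tilde\pi\times\bar\chi).
\end{equation}
Here $\gamma_\pi$ is independent of $\chi$, holomorphic for $\Re w\ge0$ and of polynomial growth on vertical strips, and $|\gamma_\pi(0)|=1$. Let $V$ be smooth, equal to $1$ near $0$ and to $0$ near $\infty$, with Mellin transform $\widetilde V$. A contour shift gives
\begin{equation}\label{AFE}
L_\pi=\sum_m\frac{\lambda_\pi(m)\chi(m)}{\sqrt m}V\Big(\frac mY\Big)+\epsilon_\chi^d\sum_m\frac{\overline{\lambda_\pi(m)\chi(m)}}{\sqrt m}V^*\Big(\frac{mY}{q^d}\Big),
\end{equation}
where $V^*(y)=-\frac1{2\pi i}\int_{(c)}\widetilde V(-w)\gamma_\pi(w)y^{-w}\,dw$ for any $c>0$.

We need a norm that penalizes concentration of $S_\alpha$ on major arcs. For $M\ge1$ and $x\in\R$, let $\mathfrak r$ be the length of a shortest non-zero vector of
\[
\Lambda_x=\{(r,M(rx-b)):r,b\in\Z\}.
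\]
This lattice has covolume $M$, and $1\le\mathfrak r\ll M^{1/2}$. Define
\[
\hgt_M(x)=M/\mathfrak r^2,\qquad\|\alpha\|_M^2=\int_0^1|S_\alpha(x)|^2\hgt_M(x)\,dx.
\]
Then $\|\alpha\|\ll\|\alpha\|_M=\|\bar\alpha\|_M$. For integers $a,k\ge1$ and $j$, the definition gives
\begin{equation}\label{ht}
\hgt_M(x+\xi/M)\ll(1+\xi^2)\hgt_M(x),\qquad\hgt_M(x)\le(ak)^2\hgt_M(ax+j/k).
\end{equation}
Hence replacing $S_\alpha(x)$ by $S_\alpha(ax)$ multiplies $\|\alpha\|_M$ by at most $a$. Multiplying $\alpha$ by a $k$-periodic function bounded by $1$ multiplies it by at most $k^2$.

\begin{lemma}\label{major}
Let $V_0\in C_c^\infty(0,\infty)$, $1\le M_0\le M$ and $\alpha_m=\lambda_F(m)m^{-1/2}V_0(m/M_0)$. Then $\|\alpha\|_M^2\ll\log2M$.
\end{lemma}

In the next two propositions $Q\le M\le Q^2$, $1\le D\le Q$, and $\alpha$ is supported on $1\le m\le M$.

\begin{prop}\label{P1}
If $\beta$ is supported on $0<|n|\le M$, then
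\[
\sum_q\Psi\Big(\frac qQ\Big)\sumstar_{\chi\bmod q}\sum_{m\ne n}\alpha_m\beta_n\chi(m)\bar\chi(n)\ll Q^\eps\Big(\frac{Q^2}D+D^3QM^{1/2}\Big)\|\alpha\|_M\|\beta\|.
\]
\end{prop}

\begin{prop}\label{P2}
Let $1\le a\le D$ and $D^2\le H\le Q^{1/2}D^{-4}$. If $\beta$ is supported on $0<|n|\le Q^2/H$, then
\[
\sum_q\Psi\Big(\frac qQ\Big)\sumstar_{\chi\bmod q}\epsilon_\chi^3\chi(a)\sum_{m,n}\alpha_m\beta_n\bar\chi(mn)\ll Q^\eps\Big(\frac{Q^2}{D^{1/2}}+\frac{D^5QM}{H^{1/10}}\Big)\|\alpha\|_M\|\beta\|.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{T3}]
Put $\xi=\sigma/100$, $Y=Q^{2-2\xi}$ and $D=Q^{\xi/10}$. Take $V=1$ on $[0,1]$ and $V=0$ on $[2,\infty)$. Let $P_1,P_2$ be the contributions of the two sums in \eqref{AFE}. After extending $\beta$ to an even sequence, we may replace $\sum^\flat$ by $\frac12\sum^*$.

In $P_1$, the terms $n=am$ give the stated main term up to $O(Q^{1+\eps}\|\beta\|)$, because half the number of primitive characters is $\phi^\flat(q)+O(1)$. For the other terms we make a smooth dyadic partition in $m$ and use Lemma \ref{major} and Proposition \ref{P1} with $M=Q^{2-\xi}$. They contribute $O(aQ^{2+\eps}D^{-1}\|\beta\|)$.

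In $P_2$, the dyadic pieces not contained in $m\le M:=Q^{1+3\xi}$ are negligible. In the others we separate $m$ from $q$ by the integral for $V^*$, with $c=1/\log Q$. Lemma \ref{major} and Proposition \ref{P2} with $H=Q^\sigma$ give $P_2\ll Q^{2+\eps}D^{-1/2}\|\beta\|$. Both errors are acceptable, since $\delta=\xi/30$.
\end{proof}

For $\Psi\ge0$ not identically zero, let $\Av$ be the mean over even primitive $\chi$ with weights proportional to $\Psi(q/Q)$. Let $\|\cdot\|_p$ be the associated $L^p$-norm. We shall deduce the following from Theorem \ref{T3}.

\begin{prop}\label{P3}
There are positive constants $c_0,C_0,C_1$, depending only on $\Psi$, such that the following hold when $Q$ is large in terms of the forms.

\textup{(i)} There are multiples $\cX$ of $L_F$ and $\cY$ of $L_fL_1$ by Dirichlet polynomials, and a decomposition $\cY=\cY'+\cY''$, with
\[
|\Av\,\cX\bar\cY|\ge c_0,\quad\|\cX\|_2\le C_0,\quad\|\cY''\|_2\le\frac{c_0}{2C_0},\quad\|\cY'\|_{24/11}\le C_1.
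\]

\textup{(ii)} There are multiples $\cX_j$ of $L_{G_j}$ by Dirichlet polynomials with $\|\cX_j\|_2\le C_1$, $\Av\,\cX_j=1+o(1)$, and $\Av\,\cX_i\bar\cX_j=1+o(1)$ for $i\neq j$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $\Psi$ supported in $[1,2]$, and let $\mu$ be the measure of the set where $\cX\cY\ne0$. On that set, H\"older's inequality gives $c_0\le c_0/2+C_0C_1\mu^{1/24}$. Thus $\mu$ is bounded below by an absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Fix $\Psi$ equal to $1$ on $[1,2]$, and let $\mu=\Av\,1_{\mathcal S}\gg\rho$. For large $Q$, the Gram matrix of the functions $\cX_j-1$ has norm at most an absolute constant $C_2$. Hence $\sum_j|\Av\,1_{\mathcal S}(\cX_j-1)|^2\le C_2\mu$. So $|\Av\,1_{\mathcal S}\cX_j|\ge\mu/2$ for all but at most $4C_2/\mu$ indices. For these, Cauchy--Schwarz shows that $\cX_j\ne0$ on a subset of $\mathcal S$ of measure at least $\mu^2/(4C_1^2)$.
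\end{proof}

\section{Preliminary}\label{S4}

We write $\iota(g)=\operatorname{diag}(g,1)$ and $\iota'(g)=\operatorname{diag}(1,g)$ for $g\in\GL_2$.

\begin{proof}[Proof of Lemma \ref{major}]
Let $\varphi$ be a smooth vector in the representation of $\GL_3(\R)$ generated by $F$, with Whittaker function $\mathcal W$. For $g\in\GL_2(\R)$, consider the function $z\mapsto\varphi\big(\mat{I_2}z01\iota(g)\big)$ on $\R^2/\Z^2$. Its Fourier coefficient at the bottom row of $\gamma\in\SL_2(\Z)$ is
\begin{equation}\label{coef}
\sum_{m\ne0}\frac{\lambda_F(|m|)}{|m|}\mathcal W\big(\iota(\operatorname{diag}(m,1)\gamma g)\big).
\end{equation}
Put $n(x)=\mat1x01$ and $a(y)=\operatorname{diag}(y^{1/2},y^{-1/2})$. By \cite[Proposition 5]{J}, we may prescribe $\mathcal W\circ\iota$ to be any smooth function that transforms by $e(x)$ under $n(x)$ and has compact support modulo these matrices. The vector $\varphi$ is unique, and by the closed graph theorem it depends continuously on that function. We take
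\[
\mathcal W\big(\iota(n(x)\operatorname{diag}(y,1)b)\big)=e(x)y^{1/2}V_0(y)\zeta(b),
\]
and zero elsewhere. Here $\zeta$ is a fixed bump function near the identity on the lower triangular matrices $b\in\SL_2(\R)$.

Define $\Theta$ on $\SL_2(\R)$ by $\Theta(n(x)a(1/M_0)b)=|S_\alpha(x)\zeta(b)|^2$, and by zero elsewhere. If $g\in\SL_2(\R)$, then \eqref{coef} at $M_0^{-1/2}g$ has squared modulus $\Theta(\gamma g)/M_0$. Cusp forms are bounded, so Bessel's inequality gives
\[
\sum_{\gamma\in n(\Z)\backslash\SL_2(\Z)}\Theta(\gamma g)\ll M_0.
\]
Let $\hgt(g)=\max_{0\ne v\in\Z^2}|vg|^{-2}$, so that $\hgt(n(x)a(1/M))=\hgt_M(x)\le M$. Multiply the last inequality by $\min(\hgt(ga(M_0/M)),M)$ and integrate over $\SL_2(\Z)\backslash\SL_2(\R)$. The set where $\hgt\ge T$ has measure $O(1/T)$, so the right side becomes $O(M_0\log2M)$. On the left we unfold. The measure is $M_0\,dx\,db$, and
\[
n(x)a(1/M_0)\,b\,a(M_0/M)=n(x)a(1/M)b'
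\]
with $b'$ bounded, because $M_0\le M$. Thus the left side is $\gg M_0\|\alpha\|_M^2$.
\end{proof}

The next lemma controls the tails that arise when we detect primitive characters.

\begin{lemma}\label{tail}
If $\alpha$ is supported on $0<|m|\le M\le Q^2$ and $D\ge1$, then
\[
\sum_{dg\ge D}\frac1d\sum_{\substack{r\ll Q/d\\(r,d)=1,\ g^2\mid r}}\ \sumstar_{b\bmod r}\Big|\sum_{g\mid m}\alpha_m\cc_d(m)e\Big(\frac{bm}r\Big)\Big|^2\ll Q^\eps\Big(\frac{Q^2}D+M\Big)\|\alpha\|^2.
\]
\end{lemma}

\begin{proof}
Insert $\cc_d(m)=\sum_{k\mid(d,m)}k\mu(d/k)$, apply Cauchy--Schwarz in $k$, and write $m=kgm'$. The map $b\mapsto kb\bmod r/g$ is $g$-to-one on reduced residues. By the additive large sieve, the triple $(d,g,k)$ contributes
\[
\ll Q^\eps\frac{k^2g}d\Big(\frac{Q^2}{d^2g^2}+\frac M{kg}\Big)\sum_{kg\mid m}|\alpha_m|^2\le Q^\eps\Big(\frac{Q^2}{D(d/k)^2}+\frac M{d/k}\Big)\sum_{kg\mid m}|\alpha_m|^2.
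\]
Now sum over $d/k$, and use the divisor bound for $k$ and $g$.
\end{proof}

\section{Proof of Proposition \ref{P1}}\label{S5}

For all integers $m,n$ we have
\[
\sumstar_{\chi\bmod q}\chi(m)\bar\chi(n)=\sum_{\substack{dr=q\\(d,r)=1}}\ \sum_{\substack{g^2\mid r\\g\mid(m,n)}}\ \sum_{c\mid r}\frac{\mu(c)\mu(d)\mu(g)}{cd}\,\cc_d(m)\cc_d(n)\cc_r(m-n).
\]
Indeed, both sides are multiplicative in $q$. For $q=p$ both equal $(1-\frac1p)\cc_p(m-n)-\frac1p\cc_p(m)\cc_p(n)$. For $q=p^j$ with $j\ge2$ both equal $(1-\frac1p)\cc_q(m-n)1_{p\nmid(m,n)}$.

Open $\cc_r(m-n)$ and apply Cauchy--Schwarz and Lemma \ref{tail}. Summed over all $m,n$, the terms with $dg\ge D$ contribute $O(Q^\eps(Q^2/D+M)\|\alpha\|\|\beta\|)$. So do the terms with $c>D$, by the case $D=1$ of the lemma and the bound $\sum_{c\mid r,\,c>D}1/c\ll Q^\eps/D$. Applying this to sequences supported at one point shows that the part with $m=n$ obeys the same bound. Since $M\le QM^{1/2}$, these terms are acceptable.

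In the remaining terms we remove the condition $(r,d)=1$ by M\"obius inversion. Let $\alpha',\beta'$ be $\alpha,\beta$ multiplied by $\cc_d(\cdot)1_{g\mid\cdot}$. Then $\|\alpha'\|_M\le d(dg)^2\|\alpha\|_M$ and $\|\beta'\|\le d\|\beta\|$. With $R=Q/d$, it therefore suffices to show, uniformly in $k\geq 1$, that
\begin{equation}\label{Rb}
\sum_{m\ne n}\alpha'_m\beta'_n\sum_{k\mid r}\Psi\Big(\frac rR\Big)\cc_r(m-n)\ll RM^{1/2}(\log Q)\|\alpha'\|_M\|\beta'\|.
\end{equation}
Take a Schwartz function $\nu_0$ with $\hat\nu_0=1$ on $[-2,2]$, and put
\[
\varrho(x)=M\sum_{k\mid r}\Psi\Big(\frac rR\Big)\sum_{\substack{b\in\Z\\(b,r)=1}}\nu_0\Big(M\Big(x-\frac br\Big)\Big).
\]
The left side of \eqref{Rb} equals $\int_0^1S_{\alpha'}(x)S_{\beta'}(-x)\big(\varrho(x)-\int_0^1\varrho\big)\,dx$.

Let $\Phi$ be a Schwartz function on $\R^2$ with $\Phi(0)=0$. For a lattice $\Lambda$ of covolume $\mathcal V$ whose shortest vector has length $\lambda$,
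\begin{equation}\label{latt}
\sum_{v\in\Lambda}\Phi(v)=\hat\Phi(0)/\mathcal V+O(1/\lambda).
\end{equation}
For $\lambda\ge1$, the sum and the main term are both $O(\lambda^{-2})$. For $\lambda<1$ we use Poisson summation. The dual lattice has successive minima $\asymp\lambda/\mathcal V$ and $\asymp1/\lambda>1$, so the sum of $|\hat\Phi|$ over its non-zero points is $O(\mathcal V/\lambda)$.

Now take $\Phi(y_1,y_2)=\Psi(y_1)\nu_0(y_2/y_1)$. We have
\[
\varrho(x)=M\sum_{t\ll R}\mu(t)\sum_{v\in\Lambda_{x,t}}\Phi(v/R),
\]
where $\Lambda_{x,t}\subset\Lambda_x$ is defined by $[t,k]\mid r$ and $t\mid b$. Its covolume does not depend on $x$, and its non-zero vectors have length at least $t\mathfrak r$. By \eqref{latt}, $\varrho(x)$ differs from a constant by $O(R(M\hgt_M(x))^{1/2}\log Q)$. The set of $x\in[0,1]$ with $\mathfrak r\le T$ has measure $O(T^2/M)$, so $\int_0^1\hgt_M^{1/2}\ll1$. We may therefore take that constant to be $\int_0^1\varrho$. Cauchy--Schwarz now gives \eqref{Rb}. \qed

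\section{Proof of Proposition \ref{P2}}\label{S6}

For $\alpha$ supported on $[1,M]$, $q\ge1$ and $d\in\Z$, put
\[
K(q,d)=\sum_m\alpha_mS(m,d;q)=\sumstar_{x\bmod q}S_\alpha(x/q)e(d\bar x/q).
\]
For $t\ge1$, fix a set $\mathcal D_t$ of representatives for the matrices of $\SL_2(\Z)$ with lower left entry $t$, modulo $n(\Z)$ on both sides. It is indexed by either diagonal entry, taken modulo $t$. We shall use the following bound, which is proved in Section \ref{S7}.

\begin{prop}\label{P4}
Let $X\ge1$, $1\le k\ll M^{1/2}$ and $W\in C_c^\infty((0,\infty)^2)$. Writing $(q',d')=(q,d)\gamma_2$, we have
\begin{align*}
\mathcal K&:=\sum_{k\mid t}t\sum_{\gamma_2\in\mathcal D_t}\sum_{(q,d)\in\Z^2}W\Big(\frac{tq}{MX},\frac{tq'}{MX}\Big)K(q,d)\overline{K(q',d')}\\
&\ll X^{14/5+\eps}M^3k^{-2}\|\alpha\|_M^2.
\end{align*}
\end{prop}

\subsection{Reduction to a bilinear form}
For $(a,q)=1$ we have
\[
\sumstar_{\chi\bmod q}\tau(\chi)^3\chi(a)\bar\chi(mn)=\sum_{\substack{dr=q\\(d,r)=1}}\mu^2(d)\cc_d(m)\cc_d(n)\phi(r)\sumstar_{x,y\bmod r}e\Big(\frac{mx+ny+\overline{ad^3xy}}r\Big).
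\]
To see this, write the summand on the left as the product of the Gauss sums of $\chi$ at $m$, $n$ and $\bar a$. Replace $\sum^*$ by $\sum_{d\mid q}\mu(d)$ times the sum over characters induced from modulus $r=q/d$. The Gauss sum at $\bar a$ vanishes unless $(d,r)=1$. In that case the Chinese remainder theorem and orthogonality give the stated term.

We insert $\phi(r)=r\sum_{c\mid r}\mu(c)/c$. The matrix $e(\overline{lxy}/r)$, indexed by reduced residues $x,y$, has norm at most $r^{1/2}$, since its singular values are absolute values of Gauss sums. So by Lemma \ref{tail}, the terms with $d\ge D$ or $c>D$ contribute $O(Q^{2+\eps}D^{-1/2}\|\alpha\|\|\beta\|)$.

For the others, we claim that
\begin{equation}\label{Tb}
\begin{split}
\mathcal T&:=\sum_{\substack{(r,l)=1\\c\mid r}}\Psi\Big(\frac rR\Big)\sumstar_{x,y\bmod r}S_\alpha\Big(\frac xr\Big)S_\beta\Big(\frac yr\Big)e\Big(\frac{\overline{lxy}}r\Big)\\
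&\ll l^{1/2}R^{3/2}M^{1+\eps}H^{-1/10}\|\alpha\|_M\|\beta\|
\end{split}
\end{equation}
whenever $1\le R\le M$, $H\ge1$, $lH\le M^{1/2}$, and $\beta$ is supported on $|n|\le N:=R^2/H$. We apply this with $R=Q/d$ and $l=ad^3$, and with $H/d^2$, $\alpha\cc_d$, $\beta\cc_d$, $u^{-1/2}\Psi(u)$ in place of $H,\alpha,\beta,\Psi$. The pair $(c,d)$ then contributes
\[
\ll c^{-1}a^{1/2}d^{16/5}Q^{1+\eps}MH^{-1/10}\|\alpha\|_M\|\beta\|.
\]
Summing over $c,d\le D$ gives Proposition \ref{P2}. It remains to prove \eqref{Tb}.

\subsection{Cauchy--Schwarz and positivity}
Fix an even smooth $\nu\ge0$ of integral $1$ supported in $[-\frac1{10},\frac1{10}]$. Then $\hat\nu\gg1$ on $[-2,2]$. For reduced fractions $x=b/r$ and $x'=b'/r'$, put $\det(x,x')=br'-b'r$. For $j,g\ge1$ define
\[
z_{j,g}(x)=\Psi\Big(\frac{jgr}R\Big)K(gr,g\bar b),\qquad
\mathcal P_{j,g}=\sum_{jlc\,\mid\,\det(x,x')}z_{j,g}(x)\overline{z_{j,g}(x')}\,(\nu*\nu)\Big(\frac{N(x-x')}{lj^3g^2}\Big).
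\]
Here $b\bar b\equiv1\bmod r$, and $(x,x')\in\mathbb Q^2$ is taken modulo simultaneous translation by $\Z$. The divisibility condition says that $x$ and $x'$ have the same image in $\mathbb P^1(\Z/jlc\Z)$. Summing over the fibres $\mathcal C$ of this map and writing $N'=N/(lj^3g^2)$, we find
\begin{equation}\label{pos}
\mathcal P_{j,g}=N'\int_0^1\sum_{\mathcal C}\Big|\sum_{x\in\mathcal C}z_{j,g}(x)\nu(N'(x-\xi))\Big|^2d\xi\ge0.
\end{equation}

Let $\mathcal C_0$ be the set of reduced fractions $b/r$ with $l\mid b$ and $c\mid r$. It is either empty or one fibre for the modulus $lc$. Substituting $b=ly$ gives
\[
\mathcal T=\sum_n\beta_n\sum_{x\in\mathcal C_0/l\Z}z_{1,1}(x)e(nx/l).
\]
The inner sum, multiplied by $\hat\nu(n/N)/N$, is a Fourier coefficient of the $l$-periodic function $\xi\mapsto\sum_{x\in\mathcal C_0}z_{1,1}(x)\nu(N(x-\xi)/l)$. The integrand in \eqref{pos} is $1$-periodic. Hence Parseval's identity and positivity give
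\begin{equation}\label{CS}
|\mathcal T|^2\ll lN\|\beta\|^2\,\mathcal P_{1,1}\le lN\|\beta\|^2\sum_{j,g}j\,\mathcal P_{j,g}.
\end{equation}

Write $\det(x,x')=jlch$, and let $\mathcal S_h$ be the part of the last sum with a given $h$. Then $\mathcal S_{-h}=\overline{\mathcal S_h}$. Suppose that $h>0$, and put $k=lch$. Attach to $x$ the matrix $\gamma=\mat b*r{\bar b}\in\SL_2(\Z)$, and likewise $\gamma'$ to $x'$. The lower left entry of $\gamma_2=\gamma^{-1}\gamma'$ is $jk$, and the integers $\bar b,\bar b'$ can be chosen in exactly one way so that $\gamma_2\in\mathcal D_{jk}$. Put $(q,d)=g(r,\bar b)$ and $(q',d')=g(r',\bar b')=(q,d)\gamma_2$. This is a bijection from the triples $(g,x,x')$ onto the pairs $(\gamma_2,(q,d))$ with $q,q'>0$. Since $x-x'=jkg^2/(qq')$, we obtain
\[
\mathcal S_h=\sum_jj\sum_{\gamma_2\in\mathcal D_{jk}}\sum_{(q,d)}W_h\Big(\frac{jq}R,\frac{jq'}R\Big)K(q,d)\overline{K(q',d')},
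\]
where $W_h(u,u')=\Psi(u)\overline{\Psi(u')}(\nu*\nu)(ch/(Huu'))$. This weight vanishes unless $ch\ll H$, and its derivatives are bounded uniformly in $c,h,H$.

\subsection{Estimates for $\mathcal S_h$}
Given $j$, $q$ and $d\bmod q$, there are $O(1)$ values $q'\asymp q$ with $q'\equiv jkd\bmod q$, and each comes from at most one term of $\mathcal S_h$. The same is true with the two pairs interchanged. So for every $h$, including $h=0$, the large sieve gives
\[
\mathcal S_h\ll\sum_jj\sum_{q\asymp R/j}\sum_{d\bmod q}|K(q,d)|^2\ll R\sum_{j\ll R}\Big(\frac{R^2}{j^2}+M\Big)\|\alpha\|^2\ll R^2M\|\alpha\|^2.
\]
We use this for $|h|\le M/R$. For $h>M/R$, the sum $k\mathcal S_h$ is exactly the sum $\mathcal K$ of Proposition \ref{P4}, with $X=kR/M\ge1$ and $k\ll lH\le M^{1/2}$. Thus
\[
\mathcal S_h\ll M^\eps R^3\big(M/(hR)\big)^{1/5}\|\alpha\|_M^2.
\]
Since $R\le M$, the two bounds give $\sum_h\mathcal S_h\ll RM^{2+\eps}H^{4/5}\|\alpha\|_M^2$. Inserting this in \eqref{CS} proves \eqref{Tb}. \qed

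\section{Proof of Proposition \ref{P4}}\label{S7}

Let $\G=\SL_3(\R)$ and let $U$ be its group of upper unipotent matrices. Let $\Gamma\subset\SL_3(\Z)$ consist of the matrices with bottom row $\equiv(0,0,*)\bmod k$. For $D_1,D_2>0$ put
\[
w(D_1,D_2)=\begin{pmatrix}0&0&-1/D_1\\0&D_1/D_2&0\\D_2&0&0\end{pmatrix}.
\]

\subsection{Double cosets}
We first show that
\begin{equation}\label{DC}
\mathcal K=\sum_\gamma S_\alpha(u_{12})\overline{S_\alpha(-u'_{12})}\,e(u_{23}+u'_{23})\,W\Big(\frac{D_1}{MX},\frac{D_2}{MX}\Big),
\end{equation}
where the sum runs over the classes in $U(\Z)\backslash\Gamma/U(\Z)$ of the form $\gamma=u\,w(D_1,D_2)\,u'$ with $u,u'\in U$. This is a version of the decomposition of K\i ral--Nakasuji \cite{KN}.

The bottom row of such a $\gamma$ is uniquely of the form $(tq',td_3,d_2)$ with $t,q'>0$, $k\mid t$ and $(q',d_3)=(t,d_2)=1$. Its orbit under $U(\Z)$ is determined by $t$, $q'$, $d_3\bmod q'$ and $d_2\bmod t$. Fix corresponding matrices $\gamma_2=\mat{a_2}{b_2}t{d_2}\in\mathcal D_t$ and $\gamma_3=\mat{a_3}{b_3}{q'}{d_3}\in\SL_2(\Z)$. Modulo $U(\Z)$ on the left, the matrices with this bottom row are
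\[
\gamma=\iota(\gamma_1)\iota'(\gamma_2)\iota(\gamma_3),\qquad\gamma_1=\mat{a_1}{b_1}{-q}{d_1}\in n(\Z)\backslash\SL_2(\Z).
\]
The stabilizer of the row in $U(\Z)$ is generated by the matrix with $(u_{12},u_{13},u_{23})=(0,-d_3,q')$. It acts by $d_1\mapsto d_1-qt$. So $d_1$ runs over the classes modulo $qt$ that are prime to $q$. Multiplying out, we find
\begin{gather*}
D_1=tq,\qquad D_2=tq',\qquad u_{12}=-a_1/q,\qquad u'_{12}=d_3/q',\\
u_{23}+u'_{23}=\frac{a_3(q'd_2-q)}{tq'}-\frac{d_1(q'-qa_2)}{tq}.
\end{gather*}
The sum over $d_1$ in a fixed class modulo $q$ vanishes unless $d=(q'-qa_2)/t$ is an integer, and then it gives a factor $t$. In that case $(q,d)\gamma_2=(q',d')$ with $d'=(q'd_2-q)/t$. The sums over $d_1\bmod q$ and $d_3\bmod q'$ are now $K(q,d)$ and $\overline{K(q',d')}$. This proves \eqref{DC}.

\subsection{Poincar\'e series}
Let $\alpha^\circ_m=\alpha_m/\hat\nu(m/M)$. Then $S_{\alpha^\circ}$ is the convolution of $S_\alpha$ with a Schwartz kernel at scale $1/M$. So $\|\alpha^\circ\|_M\ll\|\alpha\|_M$ by \eqref{ht}. Put
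\[
\psi(u)=S_{\alpha^\circ}(u_{12})e(u_{23}),\qquad y=\operatorname{diag}(M^{-2/3},M^{1/3},M^{1/3}).
\]
The map $u\mapsto y^{-1}uy$ multiplies $u_{12}$ and $u_{13}$ by $M$ and fixes $u_{23}$. Also $y^{-1}w(D_1,D_2)y=w(D_1/M,D_2/M)$. For $\kappa\in C_c(\G)$ define
\[
\Phi_0(g)=M^2\int_U\psi(u)\kappa(y^{-1}u^{-1}g)\,du,\qquad P_\kappa(g)=\sum_{\gamma\in U(\Z)\backslash\Gamma}\Phi_0(\gamma g).
\]
We give $\Gamma\backslash\G$ the measure induced by a Haar measure on $\G$ that does not depend on $k$.

\begin{lemma}\label{norm}
We have $\|P_\kappa\|^2\ll_\kappa M^3k^{-2}\|\alpha\|_M^2$.
\end{lemma}

\begin{proof}
By the Iwasawa decomposition, $\Phi_0$ is supported on points $g=uy\omega$, where $\omega$ is the product of a bounded diagonal matrix and a rotation. There the Haar measure is $\asymp M^2du\,d\omega$, and
\begin{equation}\label{seed}
\Phi_0(uy\omega)\ll\int_{|\xi|\ll1}|S_{\alpha^\circ}(u_{12}+\xi/M)|\,d\xi.
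\end{equation}
Let $\Gamma_1\subset\Gamma$ be the subgroup with bottom row $e_3=(0,0,1)$, and put
\[
\Phi_1(g)=\sum_{\gamma\in n(\Z)\backslash\SL_2(\Z)}\Phi_0(\iota(\gamma)g).
\]
Then $P_\kappa(g)=\sum_{\gamma\in\Gamma_1\backslash\Gamma}\Phi_1(\gamma g)$. Let $\mathfrak n(g)$ count the non-zero terms of this sum. Cauchy--Schwarz and unfolding give $\|P_\kappa\|^2\le\int_{\Gamma_1\backslash\G}\mathfrak n|\Phi_1|^2$.

If $\Phi_1(g)\ne0$, then $|e_3g|\asymp M^{1/3}$. The cosets counted by $\mathfrak n(g)$ are determined by their bottom rows $v$, and these satisfy $k\mid v_1,v_2$ and $|vg|\ll M^{1/3}$. On the support of $\Phi_1$, each pair $(v_1,v_2)$ allows $O(1)$ values of $v_3$. Hence, on that support,
\[
\mathfrak n(g)\ll\mathfrak n'(g):=\#\big\{(v_1,v_2)\in k\Z^2:\operatorname{dist}\big((v_1,v_2,0)g,\ \R e_3g\big)\le AM^{1/3}\big\}.
\]
The function $\mathfrak n'$ is left invariant under $\Gamma_1$ and under the group $\{u\in U:u_{12}=0\}$. The terms of $\Phi_1$ transform under the latter group by distinct characters. By orthogonality,
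\[
\|P_\kappa\|^2\ll\int_{U(\Z)\backslash\G}\mathfrak n'|\Phi_0|^2.
\]
At $g=uy\omega$ with $u_{12}=x$, the distance above is $\asymp M^{-2/3}|(v_1,M(v_1x+v_2))|$. So $\mathfrak n'(g)$ is at most the number of vectors of $k\Lambda_x$ of length $O(M)$. Since $k\ll M^{1/2}$, this number is
\[
\ll1+M^2/(k\mathfrak r)^2\ll Mk^{-2}\hgt_M(x).
\]
The lemma now follows from \eqref{seed} and \eqref{ht}.
\end{proof}

\subsection{The spectral gap}
Let $\mathcal H\subset L^2(\Gamma\backslash\G)$ be the part of the spectral decomposition that comes from cusp forms and from unitary Eisenstein series with cuspidal data, including the minimal parabolic ones. By \cite{MW}, its complement comes from the constants and from Eisenstein series induced from one-dimensional representations of $\GL_2\times\GL_1$. These have no non-degenerate Fourier coefficients along $U$. The function $P_\kappa$ has compact support, and $\psi$ is a combination of non-degenerate characters. Unfolding therefore shows that $P_\kappa\in\mathcal H$.

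Put $a_X=\operatorname{diag}(X,1,X^{-1})$. Let $\|\cdot\|_*$ be the $L^2$-Sobolev norm for the right action of $\mathrm{SO}(3)$, of a large fixed order.

\begin{lemma}\label{gap}
Let $\Omega\subset\G$ be compact. For $g\in\Omega a_X\Omega$ and $P,P'\in\mathcal H$ we have, uniformly in $k$,
\[
\langle P,P'(\cdot\,g)\rangle\ll X^{-6/5+\eps}\|P\|_*\|P'\|_*.
\]
\end{lemma}

\begin{proof}
By the direct integral decomposition, it suffices to treat the irreducible constituents of $\mathcal H$ uniformly. These are unitary and generic. So each is tempered, or is unitarily induced from a complementary series of $\GL_2(\R)$ and a character. The parameter of the complementary series is at most $\frac12-\frac1{10}=\frac25$, by Luo--Rudnick--Sarnak \cite{LRS} and, for ramified components, M\"uller--Speh \cite{MS}.

In the tempered case, \cite{CHH} bounds the coefficient by the Sobolev norms times Harish-Chandra's function $\Xi(g)\ll X^{-2+\eps}$.

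In the other case, write the coefficient in the compact picture as an integral over $\mathrm{SO}(3)$ of coefficients of the inducing representation. Put $\vartheta=2/5+\eps$. At $\operatorname{diag}(T,1)$ with $T\ge1$, the latter coefficients are $O(T^{\vartheta-1/2})$ times $\mathrm{SO}(2)$-Sobolev norms \cite[Lemma 9.1]{V2}. They are thus dominated by the positive spherical function of $\GL_2(\R)$ with parameter $(\vartheta,-\vartheta)$. By Sobolev embedding on $\mathrm{SO}(3)$ and induction in stages, the integral is dominated by the Sobolev norms times the spherical function of $\G$ with parameter $(\vartheta,0,-\vartheta)$. This function is $\ll X^{2\vartheta}\Xi(g)$; see \cite[Proposition 7.15]{Kn}.
\end{proof}

\subsection{Completion of the proof}
Put $\nu_3(u)=\nu(u_{12})\nu(u_{13})\nu(u_{23})$. Define $\varphi\in C_c^\infty(\G)$ by
\[
\varphi(u\,w(D_1,D_2)\,u')=\nu_3(u)\,W(D_1/X,D_2/X)\,\nu_3(u'),
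\]
and by zero elsewhere. Consider
\[
J(\varphi)=M^4\iint_{(U(\Z)\backslash U)^2}\psi(u)\overline{\psi(u')}\sum_{\gamma\in\Gamma}\varphi(y^{-1}u^{-1}\gamma u'y)\,du\,du'.
\]
Unfold over the double cosets and conjugate both variables by $y$. The Jacobians cancel $M^4$, and integration against $\nu_3$ turns $\alpha^\circ$ back into $\alpha$. By \eqref{DC}, we get $J(\varphi)=\hat\nu(1)^2\mathcal K$.

The function $\varphi$ is supported in $\Omega a_X\Omega$ for a fixed compact $\Omega$, and this set has volume $O(X^4)$. We claim that all its two-sided invariant derivatives are bounded uniformly in $X$. Let $w=w(D_1,D_2)$ with $D_1,D_2\asymp X$, and let $g_1,g_2$ be near the identity. To find the Bruhat coordinates of $g_1uwu'g_2$, one reorders bounded upper triangular and small lower triangular factors, and moves lower unipotent matrices across $w$. Conjugation by $w^{\pm1}$ takes lower unipotent matrices to upper ones, multiplying the off-diagonal entries by $\pm D_2/D_1^2$, $\pm D_1/D_2^2$ and $\pm1/(D_1D_2)$. These factors are bounded. Hence the new coordinates $u,u',D_1/X,D_2/X$ have bounded derivatives in $g_1,g_2$, which proves the claim.

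By the parametrix construction \cite[\S4]{Ar}, the Dirac mass at the identity equals $\kappa_1*Z_1+\kappa_2*Z_2$. Here $Z_1,Z_2$ are fixed elements of the enveloping algebra, and $\kappa_1,\kappa_2$ are fixed compactly supported functions with as many continuous derivatives as we wish. Write $\kappa^*(g)=\overline{\kappa(g^{-1})}$. Then $\varphi=\sum_{i,j}\kappa_i*\varphi_{ij}*\kappa_j^*$, where each $\varphi_{ij}$ is a two-sided derivative of $\varphi$. Substituting this and folding gives
\[
J(\varphi)=\sum_{i,j}\int_\G\varphi_{ij}(g)\,\langle P_{\kappa_i},P_{\kappa_j}(\cdot\,g)\rangle\,dg.
\]
Right derivatives of $P_\kappa$ are series of the same kind. Lemmas \ref{norm} and \ref{gap} therefore give
\[
\mathcal K\ll X^4\cdot X^{-6/5+\eps}\cdot M^3k^{-2}\|\alpha\|_M^2,
\]
as required. \qed

\section{Proof of Proposition \ref{P3}}\label{S8}

\subsection{Set up}
Let $\LL=\log Q$, $\theta=10^{-6}$ and $0<\eta<\kappa<\theta$. For $\Re s=1$ put
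\[
\mathcal E_\pi(s)=\prod_{p\le Q^\eta}L_p\Big(\frac12+\frac s\LL,\pi\times\chi\Big),\qquad\mathcal R_\pi(s)=\prod_{Q^\eta<p\le e^Q}L_p\Big(\frac12+\frac s\LL,\pi\times\chi\Big).
\]
For $v\in C_c^\infty(\R)$ and an Euler product $\Lambda(s)$ of this kind, write
\[
\Lambda[v]=\frac1{2\pi i}\int_{(1)}\Lambda(s)\tilde v(s)\,ds,\qquad\tilde v(s)=\int v(u)e^{su}\,du.
\]
This is the Dirichlet polynomial obtained by weighting the $n$th term of $\Lambda(0)$ by $v(\log n/\LL)$. Put $A_\pi[v]=(\mathcal E_\pi\mathcal R_\pi)[v]$. Our mollifier and resonator are
\[
\cM_\pi=\mathcal E_\pi^{-1}[\mathsf m],\qquad\cB_\pi=\mathcal R_\pi[\mathsf b].
\]
Here $\mathsf b\ge0$ is fixed and supported in $[-\theta,\theta]$, with $\mathsf b(0)=1$, and $\mathsf m(u)=\mathsf b(\theta u/\kappa)$.

Let $v,w\in C_c^\infty(\R)$ take values in $[0,1]$. Suppose that $v=1$ on $[0,u_0]$ and $w=1$ on $[0,u_1]$, where $u_0,u_1>0$ and $u_0+u_1>d$. Apply \eqref{AFE} with $Y=1$ and $V(y)=v(\max(0,\log y)/\LL)$. Shifting the contour far to the right shows that the dual terms with $m>Q^{u_1}$ are negligible. So we may insert $w(\log m/\LL)$ in the dual sum. With $w_s(u)=w(u)e^{-\bar su}$, we obtain
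\begin{equation}\label{AFE2}
L_\pi=A_\pi[v]+\epsilon_\chi^d\int_{(1)}k_\pi(s)\Big(\frac qQ\Big)^{ds/\LL}\,\overline{A_\pi[w_s]}\,ds+O(Q^{-100}),
\end{equation}
where
\[
k_\pi(s)=-\frac{e^{ds}\gamma_\pi(s/\LL)}{2\pi is}\int_0^\infty v'(u)e^{-su}\,du.
\]
The kernel $k_\pi$ decays rapidly, uniformly in $Q$. As $Q\to\infty$, its modulus has a limit that depends only on $d$ and $v$.

For $d=3$ we fix $v=w$, equal to $1$ on $[0,1.55]$ and supported in $[-1,1.6]$. For $d=1$ we fix $v=w$, equal to $1$ on $[0,0.55]$ and supported in $[-1,0.6]$.

\subsection{Passage to a random model}
Replace the values $\chi(p)$ by independent random variables. Each is uniform on the unit circle with probability $\omega_p$ and is $0$ otherwise. Write $\EE_0$ for the expectation when $\omega_p=1$, and $\EE_1$ when $\omega_p=(1-p^{-1})(1-p^{-2})^{-2}$. For a Dirichlet polynomial $B$ of length at most $Q^{2/j}$, the large sieve applied to $B^j$ gives
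\begin{equation}\label{LS}
\|B\|_{2j}^{2j}\ll_\Psi\EE_0|B|^{2j}.
\end{equation}
The primitive characters are counted by the Dirichlet series $\zeta(s-1)/\zeta(s)^2$. Hence, for $n\le Q^2$,
\[
\sum_{(q,n)=1}\Psi\Big(\frac qQ\Big)\phi^\flat(q)=\frac{Q^2}{2\zeta(2)^2}\prod_{p\mid n}\omega_p\int u\Psi(u)\,du+O(Q^{1+\eps}).
\]

Fix $v_0\in C_c^\infty(\R)$ equal to $1$ on $[0,2]$. Let $B$ have length at most $Q^{7/4}$. Let $C$ have length at most $Q^{3\theta}$ and coefficients $O(Q^\eps)$. Apply Theorem \ref{T3} with $\sigma=1/4$ and the weight $u^z\Psi(u)$, where $|\Re z|\le1$. Summing over the terms of $C$ gives
\begin{equation}\label{first}
\Av\big[(q/Q)^zL_FC\bar B\big]=c(z)\,\EE_1\big[A_F[v_0]C\bar B\big]+O\big((1+|z|)^AQ^{-\theta}(\EE_0|B|^2)^{1/2}\big),
\end{equation}
where $c(0)=1$ and $c(z)\ll1$.

Now let $G$ be $f\boxplus1$ or a cusp form for $\SL_3(\Z)$, and let $C'$ satisfy the same conditions as $C$. Expand $L_G$ by \eqref{AFE2}. In the dual term use $\bar\epsilon_\chi^3L_F=\gamma_F(0)\overline{L_F}$, which follows from \eqref{FE}. The polynomials $B$ that occur satisfy $\EE_0|B|^2\ll(|s|\LL)^A$, by Lemma \ref{euler}(a) below. So \eqref{first} gives
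\begin{equation}\label{mixed}
\begin{split}
\Av\big[L_FC\,\overline{L_GC'}\big]&=\EE_1\big[A_F[v_0]C\,\overline{A_G[v]C'}\big]\\
&\quad+O\Big(\int_{(1)}|k_G(s)|\,\Big|\EE_1\big[A_F[v_0]C'\,\overline{A_G[w_s]C}\big]\Big|\,|ds|+Q^{-\theta/2}\Big).
\end{split}
\end{equation}

\subsection{Euler products}
The next computation follows the treatment of smooth sieve weights in \cite[Appendix D]{GT}. Let $\pi$ range over a finite set of distinct forms, each of which is $1$, $f$ or a cusp form for $\SL_3(\Z)$. Let $\Lambda$ be a product of a fixed number of factors $\mathcal E_\pi(s)^{\pm1}$ and $\mathcal R_\pi(s)$. Each factor has its own variable $s$, with $\Re s=1$ and $|s|\le T$. Define $\varphi_\pi(u)$ as the sum of $\pm e^{-su}1_{u\le\eta}$ over the factors $\mathcal E_\pi(s)^{\pm1}$ and of $e^{-su}1_{u>\eta}$ over the factors $\mathcal R_\pi(s)$. Let $\Lambda'$ be another such product, with functions $\varphi'_\pi$.

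\begin{lemma}\label{euler}
Let $\EE$ be $\EE_0$ or $\EE_1$.

\textup{(a)} We have $\EE\,\Lambda\overline{\Lambda'}\ll_\eta T^A\LL^{\sum_\pi\varphi_\pi(0)\varphi'_\pi(0)}$.

\textup{(b)} If all $\varphi_\pi(0)$ and $\varphi'_\pi(0)$ vanish, then as $Q\to\infty$,
\[
\EE\,\Lambda\overline{\Lambda'}\longrightarrow I:=\exp\Big(\sum_\pi\int_0^\infty\varphi_\pi(u)\overline{\varphi'_\pi(u)}\,\frac{du}u\Big).
\]

\textup{(c)} Suppose in addition that there are three forms, and that for each $\pi$ the products $\Lambda,\Lambda'$ contain exactly one factor $\mathcal R_\pi$ each, with variables $s_\pi,s'_\pi$. Then $\eta^3I\ll T^A$ uniformly in $\eta$, and
\[
\lim_{\eta\to0}\eta^3I=e^{-3\gamma_0}\prod_\pi\int_0^\infty e^{-(s_\pi+\overline{s'_\pi})u}\,du,
\]
where $\gamma_0$ is Euler's constant.
\end{lemma}

\begin{proof}
We use Selberg orthogonality, which is unconditional in degree at most four \cite{LWY,AS}:
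\begin{equation}\label{SO}
\sum_{p\le x}\frac{\lambda_\pi(p)\overline{\lambda_{\pi'}(p)}(\log p)^2}p=\frac{1_{\pi=\pi'}}2(\log x)^2+O(\log x).
\end{equation}
Let $\rho_p$ be the largest modulus of a Satake parameter of our forms at $p$. Then $\rho_p\le p^{2/5}$ by \cite{LRS}. The coefficients of the Hecke polynomials have modulus $1$ or $|\lambda_\pi(p)|$, so also $\rho_p\ll1+\sum_\pi|\lambda_\pi(p)|$. Put $u_p=\log p/\LL$ and $b_p=\sum_\pi\lambda_\pi(p)\varphi_\pi(u_p)$, and define $b'_p$ in the same way. By independence,
\[
\EE\,\Lambda\overline{\Lambda'}=\prod_{p\le e^Q}\Big(1+\frac{b_p\overline{b'_p}}p+O(\rho_p^2p^{-6/5})\Big),
\]
and the error terms are summable by \eqref{SO}. The product is thus $\exp(\sum_pb_p\overline{b'_p}/p)$ times a bounded factor. In case (b), this factor tends to $1$ by dominated convergence, because each fixed Euler factor of $\Lambda$ and $\Lambda'$ tends to $1$. Partial summation with \eqref{SO} then proves (b).

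For (a), use $\varphi_\pi(u)=\varphi_\pi(0)+O(Tu)$ for $u\le\eta/T$, and $\varphi_\pi(u)\ll e^{-u}$ otherwise. Then \eqref{SO} gives
\[
\sum_p\frac{b_p\overline{b'_p}}p=\sum_\pi\varphi_\pi(0)\varphi'_\pi(0)\log\LL+O_\eta(\log2T).
\]
This also holds if the first range contains no prime, since then $\log\LL\ll_\eta\log2T$.

In (c), the integrals over $[0,\eta]$ are $O(\log2T)$ and tend to $0$ with $\eta$. For $\Re z=2$, the quantity $\eta\exp(\int_\eta^\infty e^{-zu}\,du/u)$ is uniformly bounded and tends to $e^{-\gamma_0}/z$.
\end{proof}

Below we first let $Q\to\infty$ and then $\eta\to0$. The polynomial bounds in (a) and (c) allow us to take both limits under all integrals over the variables $s$. Already after the first limit, the resulting expressions do not depend on the forms. In the second limit, each mollifier contributes the factor $\mathsf m(0)=1$.

\subsection{Proof of part (i)}
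Take
\[
\cX=\eta^{3/2}L_F\cM_F\cB_f\cB_1,\qquad\cY=\eta^{3/2}L_fL_1\cM_f\cM_1\cB_F.
\]
Apply \eqref{mixed} with $G=f\boxplus1$, $C=\cM_F\cB_f\cB_1$ and $C'=\cM_f\cM_1\cB_F$. In the second term, $\varphi_\pi(0)\varphi'_\pi(0)=-1$ for each of the three forms. That term is therefore $O_{\kappa,\eta}(\LL^{-3})$. The first term falls under Lemma \ref{euler}(c). Since $v(u+u')=1$ for $0\le u,u'\le\theta$, we obtain
\[
\lim_{\eta\to0}\lim_{Q\to\infty}\Av\,\cX\bar\cY=e^{-3\gamma_0}\Big(\int_0^\infty\mathsf b\Big)^3=:2c_0.
\]

For the upper bounds we expand the $L$-values by \eqref{AFE2} and apply Minkowski's inequality. Inside an absolute value we may drop the root numbers and the complex conjugations. We then apply \eqref{LS}. For $\cX$, Lemma \ref{euler}(c) gives
\[
\lim_{\eta\to0}\lim_{Q\to\infty}\eta^3\,\EE_0\big|A_F[w_s]\cM_F\cB_f\cB_1\big|^2=e^{-3\gamma_0}\int_0^\infty|w_s|^2\cdot\Big(\int_0^\infty\mathsf b^2\Big)^2\ll1,
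\]
and the same holds with $v$ in place of $w_s$. Hence
\[
\limsup_{\eta\to0}\limsup_{Q\to\infty}\|\cX\|_2\le C_0/2,
\]
with $C_0$ independent of $\kappa$.

For $L_f$ we choose $v=1$ on $[0,1+3\kappa]$ with support in $[-1,1+4\kappa]$, and $w=1$ on $[0,1-2\kappa]$ with support in $[-1,1-\kappa]$. Put
\[
L_f''=A_f[v-w],\qquad L_f'=L_f-L_f'',
\]
and split $\cY=\cY'+\cY''$ accordingly. After expanding $L_1$, the polynomials in $\cY''$ have length at most $Q^{1.7}$. Since $\int_0^\infty(v-w)^2\le6\kappa$, the same argument gives
\[
\limsup_{\eta\to0}\limsup_{Q\to\infty}\|\cY''\|_2\ll_\Psi\kappa^{1/2}.
\]
We fix $\kappa$ so that this bound is at most $c_0/(4C_0)$, and then fix $\eta$ sufficiently small. The first three assertions of (i) now hold for large $Q$.

Finally, H\"older's inequality gives
\[
\|\cY'\|_{24/11}\le\|L_f'\cM_f\|_4\,\|L_1\cM_1\|_6\,\|\cB_F\|_{24}.
\]
By \eqref{AFE2}, $L_f'$ involves only $A_f[w]$ and $A_f[w_s]$. So the three factors are built from polynomials of length at most $Q$, $Q^{2/3}$ and $Q^{1/6}$ respectively. Thus \eqref{LS} applies with $j=2,3,12$. By Lemma \ref{euler}(a) and (b), the upper limit of each norm is bounded in terms of $\kappa$, $\eta$ and $\Psi$ alone. This proves (i).

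\subsection{Proof of part (ii)}
Keep $\kappa$ and $\eta$ fixed, and take $\cX_j=L_{G_j}\cM_{G_j}$. The bound for $\|\cX_j\|_2$ follows as above from \eqref{AFE2}, \eqref{LS} and Lemma \ref{euler}. By \eqref{first} with $B=1$, we have $\Av\,\cX_j=1+o(1)$.

For $i\ne j$, apply \eqref{mixed} with $F=G_i$, $G=G_j$, $C=\cM_{G_i}$ and $C'=\cM_{G_j}$. The second term is $O(\LL^{-2})$ by Lemma \ref{euler}(a). In the first term no form occurs in both Euler products, so $I=1$ in Lemma \ref{euler}(b). The limit is therefore $v_0(0)v(0)\mathsf m(0)^2=1$. \qed

\end{document}
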